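\documentclass[11pt]{article}

\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{conj}[theorem]{Conjecture}

\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\C{\mathbb C}
\def\cU{\mathcal U}
\def\cN{\mathcal N}
\def\cD{\mathcal D}
\def\cT{\mathcal T}
\def\cL{\mathcal L}
\def\cV{\mathcal V}
\def\fa{\mathfrak a}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\fr}{fr}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title{On the Hanna Neumann inequality in arbitrary groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
Let $\beta$ denote the first $L^2$-Betti number. Let $G$ be a group in which
$\beta(L)\ge b>0$ for every finitely generated subgroup $L$ containing a
non-abelian free group. We prove that
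$\sum_{KgH}\beta(K\cap gHg^{-1})\le\beta(H)\beta(K)/b$ whenever $H$ and $K$
are finitely generated free, or free-by-amenable, subgroups of $G$. If $G$ is
itself free-by-amenable, this gives the optimal constant. We deduce the
conjecture of Fisher and Morales that a torsion-free group with a finite
abelian hierarchy, hyperbolic relative to virtually abelian subgroups, is
$L^2$-Hall and satisfies the strengthened Hanna Neumann inequality.
\end{abstract}

\section{Introduction}

All groups in this paper are countable, and $\beta(\cdot)$ is the first
$L^2$-Betti number. Thus $\beta(H)=r-1$ if $H$ is free of rank $r\ge1$. For
subgroups $H$ and $K$ of a group $G$ we put
$$
N(H,K)=\sum_{KgH}\beta(K\cap gHg^{-1}),
$$
where the sum runs over the double cosets. A classical problem is to bound
$N(H,K)$ by means of $\beta(H)$ and $\beta(K)$ when $H$ and $K$ are finitely
generated.

We first recall what is known. If $G$ is free, then
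\begin{equation}
\label{SHN}
N(H,K)\le\beta(H)\beta(K).
\end{equation}
This is the strengthened Hanna Neumann conjecture, proved by Friedman
\cite{Fri15} and by Mineyev \cite{Min12}. Klyachko and Zakharov \cite{KZ}
gave a version for virtually free groups. For free products, Dicks and Ivanov
\cite{DI08} derived a bound from a Kemperman type inequality for product
sets. For torsion-free locally quasiconvex subgroups, Lazarovich and Munro
\cite{LM} obtained a bound depending on the ranks and on the ambient group.

Antol\'{\i}n and Jaikin-Zapirain \cite{AJ22} extended (\ref{SHN}) to surface
groups with the help of two notions. A subgroup $H$ is
\emph{$L^2$-independent} in $G_1$, where $H\le G_1\le G$, if the kernel of
$$
H_1(H;\cU(G))\to H_1(G_1;\cU(G))
$$
has dimension zero. Here $\cU(G)$ is the algebra of affiliated operators. The
group $G$ is \emph{$L^2$-Hall} if every finitely generated subgroup is
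$L^2$-independent in a subgroup of finite index. Along these lines
(\ref{SHN}) was proved by Brown and Kharlampovich \cite{BK} for hyperbolic
limit groups. Fisher and Morales \cite{FM} proved it for all limit groups,
and for those graphs of free groups with cyclic edge groups that are
hyperbolic relative to virtually abelian subgroups.

A group has a \emph{finite abelian hierarchy} if it is built from the trivial
group in finitely many steps, each of which is a passage to a finite index
overgroup, or an amalgam or HNN extension over a finitely generated free
abelian group. Let $\bar\chi=\max\{0,-\chi\}$. The results above led Fisher
and Morales \cite[Conjecture 1.3]{FM} to the following.

\begin{conj}
\label{conj:FM}
Let $G$ be a torsion-free group that has a finite abelian hierarchy and is
hyperbolic relative to virtually abelian subgroups. Then $G$ is $L^2$-Hall,
and all finitely generated $H,K\le G$ satisfy
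$$
\sum_{KgH}\bar\chi(K\cap gHg^{-1})\le\bar\chi(H)\bar\chi(K).
$$
\end{conj}

There is an obvious obstruction to (\ref{SHN}). If $H$ is a free subgroup of
rank two in $K$, then $N(H,K)\ge1$, so $\beta(K)$ must be at least $1$.
Accordingly, let $b(G)$ be the infimum of $\beta(L)$ over the finitely
generated subgroups $L\le G$ that contain a non-abelian free group, with
$b(G)=\infty$ if there are none. A group is \emph{free-by-amenable} if it has
a free normal subgroup, of any rank, with amenable quotient. Our main result
says that for such subgroups there is no other obstruction, whatever the
ambient group is.

\begin{theorem}
\label{thm:main}
Let $G$ be any group with $b(G)>0$. If $H$ and $K$ are finitely generated
free-by-amenable subgroups of $G$, then
$$
N(H,K)\le\frac{\beta(H)\beta(K)}{b(G)}.
$$
\end{theorem}
{\bf Remark } If $G$ is itself free-by-amenable and $c>0$, then the example
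above shows that $N(H,K)\le c\,\beta(H)\beta(K)$ holds for all finitely
generated $H,K\le G$ if and only if $c\,b(G)\ge1$.\\

We do not assume that $G$ is orderable or residually finite, that it acts on
a tree, or that it satisfies the Atiyah conjecture. For example, $\beta(L)$
is at least the deficiency of $L$ minus one. So (\ref{SHN}) holds for the
free subgroups of any group whose non-cyclic finitely generated subgroups
have finite presentations of deficiency at least two. We do not know whether
the assumption that $H$ and $K$ are free-by-amenable can be dropped.

The proof also leads to the $L^2$-Hall property. A subgroup is
\emph{separable} if it is an intersection of subgroups of finite index.

\begin{theorem}
\label{thm:hall}
Let $G$ be a finitely presented torsion-free free-by-(elementary amenable)
group with $b(G)>0$. Then every finitely generated separable subgroup of $G$
is $L^2$-independent in a subgroup of finite index.
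\end{theorem}

From these two theorems we deduce the following.

\begin{theorem}
\label{thm:FM}
Conjecture~\ref{conj:FM} is true.
\end{theorem}

Theorem~\ref{thm:main} allows torsion, as the next application illustrates.

\begin{cor}
\label{cor:klein}
If $G\le{\rm PSL}_2(\C)$ is discrete of infinite covolume, and $H,K\le G$ are
finitely generated, then $N(H,K)\le84\,\beta(H)\beta(K)$. If $G$ is
torsion-free, then (\ref{SHN}) holds.
\end{cor}
{\bf Remark } The constant $84$ is attained when $H=K=G$ is the rotation
subgroup of the Coxeter group $[3,3,7]$, whose Euler characteristic is
$-1/84$.\\

Our method has a parallel in additive theory. B\"or\"oczky, P\'alfy and Serra
\cite{BPS} estimate product sets in arbitrary torsion-free groups, where no
order is available, by the isoperimetric method of Hamidoune \cite{Ham96}.
They first replace a set by an atom, that is, by a smallest extremal set.
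Then they show that a set with too small a boundary spreads over a subgroup
of a forbidden kind. Our argument has a similar outline, with modules in place of finite
sets, although no statement of \cite{BPS} is used. If $N(H,K)$ is too large,
then a certain module has non-zero homology on a free subgroup, and an atom
is such a subgroup of minimal rank. In Section~\ref{sec:atoms} we show that
the conjugates of $H$ cover the homology of an atom many times. In
Section~\ref{sec:proof} this property spreads to a subgroup $L$, and forces
$\beta(L)$ to be too small. Section~\ref{sec:hier} deals with hierarchies.

Two ideas are borrowed. The kernel of a generic map is the tool of
Friedman \cite{Fri15}. Enlarging a subgroup without creating new
$L^2$-homology goes back to Peterson and Thom \cite{PT11} and to
Jaikin-Zapirain \cite{Jai}.

\section{Fragments and atoms of modules}
\label{sec:atoms}

For a group $\Gamma$, let $\cN(\Gamma)$ be its von Neumann algebra and
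$\cU(\Gamma)$ the algebra of affiliated operators. We use the following
standard facts, see L\"uck \cite{Luc02}. The ring $\cU(\Gamma)$ is von
Neumann regular. Its left modules have a dimension in $[0,\infty]$, which is
additive on exact sequences and continuous on directed unions. If
$\Gamma_0\le\Gamma$, then induction from $\cU(\Gamma_0)$ to $\cU(\Gamma)$ is
faithful, exact and preserves dimension, and elements of distinct cosets
$\Gamma_0\gamma$ are linearly independent over $\cU(\Gamma_0)$. The $i$-th
$L^2$-Betti number of $\Gamma_0$ is $\dim H_i(\Gamma_0;\cU(\Gamma))$.

In this section we fix a group $G$ and a countable $G$-set $\Omega$. Let
$F=\C(t_\omega:\omega\in\Omega)$ be the field of rational functions, on which
$G$ acts by permuting the variables. Let $\Lambda$ be the free abelian group
generated by the variables, and put
$$
\Gamma=\Lambda\rtimes G,\qquad\cU=\cU(\Gamma).
$$
Then $F\subset\cU(\Lambda)$, and the skew group ring $F*G$ is a subring of
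$\cU$. For $L\le G$, an \emph{$L$-module} is a left $F*L$-module, that is, an
$F$-space with a semilinear action of $L$. Unadorned tensor products are
taken over $F$ and carry the diagonal action. We write
$$
V_L(M)=\Tor_1^{F*L}(\cU,M),
$$
so that $V_L(F)=H_1(L;\cU)$. For an $L$-set $Y$, let $FY$ be the module with
basis $\{\delta_y:y\in Y\}$, and let $I(Y)$ be the kernel of the augmentation
$FY\to F$. Shapiro's lemma gives
\begin{equation}
\label{shapiro}
\dim V_K(F[G/H])=N(H,K)=N(K,H).
\end{equation}

Now let $S\le G$ be a finitely generated free subgroup, and let $A=F*S$. We
need two known facts about $A$.

First, $A$ is a free ideal ring, so submodules of free modules are free. It
has a universal division ring of fractions $\cD$, which is a universal
localization of $A$ (Cohn \cite{Coh06}). Hence $\Tor_1^A(\cD,\cD)=0$ by
Bergman and Dicks \cite{BD78}.

Secondly, the embeddings of $A$ into $\cU$ and into the Malcev--Neumann
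division ring $F((S))$, defined by a bi-invariant order of $S$, both extend
to $\cD$. Indeed, a division ring generated by $A$ is called Hughes-free if,
for every finitely generated subgroup $S_0\rtimes\langle s\rangle$ of $S$
with $s\ne1$, the powers of $s$ are linearly independent over the division
ring generated by $F*S_0$. Such a ring is unique by Hughes \cite{Hug70}, and
$\cD$ is Hughes-free by Lewin and Lewin \cite{LL78}. The division closures of
$A$ in $F((S))$ and in $\cU(\Lambda\rtimes S)$ are Hughes-free by the
independence of cosets. The latter closure is a division ring by
Jaikin-Zapirain and L\'opez-\'Alvarez \cite{JL20}, as $\Lambda\rtimes S$ is
locally indicable.

It follows that $V_S(M)=\cU\otimes_\cD\Tor_1^A(\cD,M)$, and that $V_S$ is
left exact. By taking direct limits, $V_{S'}$ is left exact for every
$S'\le S$. If $S$ has rank at most one, then $\cD$ is an Ore localization and
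$V_S=0$.

An $S$-module $M$ is \emph{torsion} if $\cD\otimes_AM=0$, and
\emph{torsion-free} if it embeds into a $\cD$-space. Every homomorphism from
a torsion module to a torsion-free one is zero. The \emph{fragment} of $M$ is
$$
\fr M=\ker(M\to\cD\otimes_AM).
$$
The first three lemmas are known in essence, and we prove them in the form
that we need. For the first one, compare \cite{Jai}.

\begin{lem}
\label{fragment}
If $M$ is torsion-free, then $V_S(M)=0$. For any $S$-module $M$, the fragment
$\fr M$ is torsion, $M/\fr M$ is torsion-free, and $V_S(\fr M)=V_S(M)$. If
$M$ is finitely generated, then so is $\fr M$.
\end{lem}
{\bf Remark } If $M$ is finitely presented, then $\fr M$ is therefore the
largest submodule $M'$ that minimizes
$\dim_\cD(\cD\otimes_AM')-\dim V_S(M')$. This quantity takes the place of the
boundary $|XC|-|X|$ in \cite{BPS}.\\
{\it Proof: } The first claim follows from left exactness and
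$\Tor_1^A(\cD,\cD)=0$. The module $W=M/\fr M$ embeds into $\cD\otimes_AM$,
and $\cD\otimes_AM\to\cD\otimes_AW$ is an isomorphism. So the long exact
sequence gives the second claim. Finally, let $M$ be finitely generated, and
write $W=A^d/Z$. Then $Z$ is free and $\cD\otimes_AZ$ embeds into $\cD^d$.
Hence $W$ is finitely presented, and $\fr M$ is finitely generated. \ Q.E.D.

The use of series in the next proof is close to an argument of
Jaikin-Zapirain and Linton \cite{JLi25}.

\begin{lem}
\label{twist}
If $W$ is a torsion-free $S$-module, then so is $M\otimes W$ for every
$S$-module $M$.
\end{lem}
{\it Proof: } It is enough to consider $W=F((S))$. Let $M((S))$ consist of
the formal sums $\sum m_gg$, $m_g\in M$, with well-ordered support in $S$. It
is a vector space over $F((S))$, and hence over $\cD$, under
$$
\Big(\sum_hf_hh\Big)\Big(\sum_gm_gg\Big)=\sum_{h,g}f_h\,(hm_g)\,hg.
$$
The map $m\otimes\sum f_gg\mapsto\sum(f_gm)g$ is a homomorphism of
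$S$-modules. Using an $F$-basis of $M$, we see that it is injective.
\ Q.E.D.

For $F=\C$ and a transitive action, the next statement is essentially the
$L^2$-subgroup rigidity of free groups, due to Jaikin-Zapirain \cite{Jai}.
Our proof is different. It compares a smallest element of the fragment with
its multiples, in the spirit of the linear atoms of Bachoc, Serra and Z\'emor
\cite{BSZ}.

\begin{lem}
\label{perm}
For any $S$-set $Y$, the fragment of $I(Y)$ is spanned by the differences
$\delta_x-\delta_y$ that it contains.
\end{lem}
{\it Proof: } Let $U=\fr I(Y)$, $E=FY/U$ and $W=I(Y)/U$, and let $e_y\in E$
be the image of $\delta_y$. Consider the homomorphism
$\Delta:FY\to E\otimes E$ given by $\delta_y\mapsto e_y\otimes e_y$. Applying
the augmentation to the second factor turns $\Delta$ into the quotient map.
Hence $\Delta(U)\subset E\otimes W$, and $\Delta(U)=0$ by
Lemmas~\ref{fragment} and \ref{twist}. This means that
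$$
\sum a_y\delta_y\in U\quad\mbox{implies}\quad\sum\xi(e_y)a_y\delta_y\in U
$$
for every linear form $\xi$ on $E$.

Let $u=\sum a_y\delta_y$ be a non-zero element of $U$ whose support is
minimal under inclusion, and let $a_x\ne0$. The element
$\sum(\xi(e_y)-\xi(e_x))a_y\delta_y$ of $U$ has smaller support, so it is
zero for every $\xi$. Therefore $\delta_y-\delta_x\in U$ whenever $a_y\ne0$,
and $u=\sum a_y(\delta_y-\delta_x)$. The elements of minimal support span
$U$. \ Q.E.D.

The remaining two statements of this section are new.

\begin{lem}
\label{split}
Let $U$ be a torsion $S$-module with $V_S(U)\ne0$. Let $\varphi:E\to F$ and
$\sigma:U\to U\otimes E$ be homomorphisms of $S$-modules such that
$W=\ker\varphi$ is torsion-free and $(1\otimes\varphi)\sigma$ is the
identity. Then there is a $q\in E$ with $\varphi(q)=1$ whose stabilizer
$S'\le S$ satisfies $V_{S'}(U)\ne0$.
\end{lem}
{\it Proof: } For a linear form $\xi$ on $E$, let $T_\xi=(1\otimes\xi)\sigma$.
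This is an $F$-linear operator on $U$, and $T_\varphi$ is the identity. Let
$\tau=(\sigma\otimes1)\sigma:U\to U\otimes E\otimes E$, and let $\tau'$ be
$\tau$ followed by the exchange of the last two factors. Applying $\varphi$
to the last factor turns both maps into $\sigma$. So $\tau-\tau'$ takes
values in $U\otimes E\otimes W$, and it vanishes by Lemma~\ref{twist}. Hence
the operators $T_\xi$ commute.

For a finite dimensional subspace $C\subset E$, let
$\cT_C=\{T_\xi:\xi(C)=0\}$. We have
$$
\cT_C+\cT_{C'}=\cT_{C\cap C'}\quad\mbox{and}\quad
s\cT_Cs^{-1}=\cT_{sC}\mbox{ \ for $s\in S$.}
$$
Since $\sigma(u)$ is a finite sum of tensors, each $u\in U$ is killed by some
$\cT_C$, and the vectors $T_\xi u$ form a finite dimensional space. Let $U_d$
consist of the elements killed by some product $\cT_{C_1}\cdots\cT_{C_m}$
with all $\dim C_i\le d$. These are $S$-submodules, they are invariant under
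the operators, and their union is $U$. The finite dimensionality just noted
gives
\begin{equation}
\label{closed}
\mbox{if $\dim C\le d$ and $\cT_Cu\subset U_d$, then $u\in U_d$.}
\end{equation}

We claim that $V_S(U_d/U_{d-1})=0$ for $d\ge2$. If $\dim C=d$, let $U_d^C$ be
defined like $U_d$, but with all $C_i\ne C$. An element of $U_d$ lies in all
but finitely many $U_d^C$, so there is a homomorphism of $S$-modules
\begin{equation}
\label{embed}
U_d/U_{d-1}\to\bigoplus_{\dim C=d}U_d/U_d^C.
\end{equation}
Suppose that $u\in U_d\setminus U_{d-1}$ lies in every $U_d^C$. We apply the
factors of a product killing $u$ one at a time. This yields a
$u'\notin U_{d-1}$, still lying in every $U_d^C$, and a $C$ of dimension at
most $d$ with $\cT_Cu'\subset U_{d-1}$. By (\ref{closed}) we have $\dim C=d$.
As $u'\in U_d^C$, the same procedure applied to $u'$ yields a
$u''\notin U_{d-1}$ and a $C'\ne C$ of dimension at most $d$ with
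$\cT_{C'}u''\subset U_{d-1}$. By commutativity also
$\cT_Cu''\subset U_{d-1}$. Thus $\cT_{C\cap C'}u''\subset U_{d-1}$, which
contradicts (\ref{closed}). So (\ref{embed}) is injective.

Next, $S$ permutes the summands in (\ref{embed}) freely. Indeed, suppose that
$sC=C$ with $s\ne1$. Since $d\ge2$, there is a non-zero $w\in C\cap W$. The
vectors $w,sw,s^2w,\ldots$ are linearly dependent, so a non-zero element of
$A$ kills $w$. This is impossible in a $\cD$-space. Hence the direct sum in
(\ref{embed}) is a free $A$-module, and the claim follows from
Lemma~\ref{fragment}.

We conclude that $V_S(U_1)\ne0$. In the commutative algebra generated by the
operators, the $\cT_C$ belonging to distinct lines generate comaximal ideals,
and $\cT_C$ contains the identity if $C\subset W$. By the Chinese remainder
theorem,
$$
U_1=\bigoplus_{\varphi(q)=1}U(q),
$$
where $U(q)$ consists of the elements killed by a power of $\cT_{Fq}$. Since
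$sU(q)=U(sq)$, Shapiro's lemma gives a $q$ whose stabilizer $S'$ satisfies
$V_{S'}(U(q))\ne0$. Then $V_{S'}(U)\ne0$ by left exactness. \ Q.E.D.

Let $R$ be a $G$-module. An \emph{atom} for $R$ is a finitely generated free
subgroup $S\le G$ such that $V_S(R)\ne0$, while $V_{S'}(R)=0$ for all
$S'\le S$ of smaller rank. Atoms are non-abelian. Every finitely generated
free subgroup $S$ with $V_S(R)\ne0$ contains an atom.

From now on let $\Omega=X\times\{1,\ldots,j\}$ for a $G$-set $X$ and some
$j\ge1$. The \emph{generic map} is the homomorphism of $G$-modules
$$
\Psi=(\Psi_1,\ldots,\Psi_j):FX\to F^j,\qquad\Psi_l(\delta_x)=t_{x,l}.
$$

\begin{prop}
\label{atom}
If $S$ is an atom for $R=\ker\Psi$, then $\Psi$ induces a surjection
$V_S(FX)\to V_S(F)^j$.
\end{prop}
{\it Proof: } Let $U$ be the fragment of the $S$-module $R$, so that
$V_S(U)\ne0$. Put $Q=FX/U$, and write $[v]$ for the class of $v\in FX$. Then
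$\Psi$ is defined on $Q$, where its kernel is the torsion-free module
$W=R/U$.

Let $\partial_{x,l}$ act on $FX$ by differentiating the coefficients with
respect to $t_{x,l}$. We define
$$
\sigma_l:U\to FX\otimes Q,\qquad
\sigma_l(u)=-\sum_{x\in X}\delta_x\otimes[\partial_{x,l}u].
$$
The sum is finite. The map is $F$-linear by the Leibniz rule, because
$[u]=0$. It commutes with $S$, because $s\partial_{x,l}=\partial_{sx,l}s$.
For $u=\sum u_x\delta_x\in U$ we have $\sum_xu_xt_{x,m}=0$ for all $m$.
Differentiating this identity, we see that $\Psi_m(\partial_{x,l}u)$ equals
$-u_x$ if $m=l$, and $0$ otherwise. Therefore
\begin{equation}
\label{derivative}
(1\otimes\Psi)\sigma_l(u)=u\otimes e_l,
\end{equation}
where $e_1,\ldots,e_j$ is the standard basis of $F^j$. By (\ref{derivative}),
the image of $\sigma_l(U)$ in $Q\otimes Q$ lies in $Q\otimes W$, so it is
zero by Lemma~\ref{twist}. Hence $\sigma_l(U)\subset U\otimes Q$.

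Let $E$ consist of those $q=(q_1,\ldots,q_j)\in Q^j$ for which there is a
$\varphi(q)\in F$ with $\Psi(q_l)=\varphi(q)e_l$ for all $l$. Then
$\ker\varphi=W^j$. By (\ref{derivative}), the map
$\sigma=(\sigma_1,\ldots,\sigma_j)$ sends $U$ into $U\otimes E$, and
$(1\otimes\varphi)\sigma$ is the identity. Lemma~\ref{split} gives a $q\in E$
with $\varphi(q)=1$ whose stabilizer $S'$ satisfies $V_{S'}(U)\ne0$, and
hence $V_{S'}(R)\ne0$.

Let $Y=Sq\subset E$. The homomorphism $FY\to E$, $\delta_y\mapsto y$, maps
$I(Y)$ into $W^j$. So it kills $\fr I(Y)$, but it kills no non-zero
difference. By Lemma~\ref{perm} we have $\fr I(Y)=0$, and thus
$$
V_{S'}(F)=V_S(FY)\to V_S(F)
$$
is injective. Hence the rank of $S'$ is at most that of $S$, and the ranks
are equal since $S$ is an atom. The displayed map is thus induced from an
injective map between $\cD$-spaces of the same finite dimension, so it is
bijective.

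Now $e_l\mapsto q_l$ defines a homomorphism of $S'$-modules $F^j\to Q$ that
is a right inverse of $\Psi$. So the bijection $V_{S'}(F)^j\to V_S(F)^j$
factors through the map $V_S(Q)\to V_S(F)^j$, which is therefore surjective.
Finally, $V_S(FX)\to V_S(Q)$ is surjective because $U$ is torsion. \ Q.E.D.

\section{Large intersections}
\label{sec:proof}

We keep the notation of Section~\ref{sec:atoms}. Theorem~\ref{thm:main} will
be obtained from Proposition~\ref{atom} and two lemmas. The first one passes
from free to free-by-amenable groups, by the F{\o}lner argument of Cheeger
and Gromov \cite{CG86} and Elek \cite{Ele03}.

\begin{lem}
\label{amenable}
Let $K\le G$ be free-by-amenable, let $M$ be a $K$-module, and let $i\ge1$.
If $\Tor_i^{F*S}(\cU,M)=0$ for every finitely generated free $S\le K$, then
$\dim\Tor_i^{F*K}(\cU,M)=0$.
\end{lem}
{\bf Remark } For $i\ge2$ the hypothesis always holds. In particular, the
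$L^2$-Betti numbers of $K$ vanish in degrees at least two.\\
{\it Proof: } Let $K_0$ be a free normal subgroup with $K/K_0$ amenable. Put
$\Gamma_0=\Lambda\rtimes K_0$ and $\Gamma_1=\Lambda\rtimes K$, and write
$\cU_0$, $\cU_1$ for their algebras of affiliated operators. For
$\Phi\subset K/K_0$, let $B_\Phi\subset\cU_1$ be the free left $\cU_0$-module
spanned by representatives of $\Phi$. Let
$B=B_{K/K_0}=\cU_0\otimes_{F*K_0}(F*K)$.

If $\Phi$ is finite and $Z$ is a $\cU_1$-submodule of $\cU_1^m$, then
\begin{equation}
\label{trace}
\dim_{\cU_0}(Z\cap B_\Phi^m)\le|\Phi|\dim_{\cU_1}Z.
\end{equation}
To see this, let $p$ be the projection of $\ell^2(\Gamma_1)^m$ onto the
closure of $Z\cap\cN(\Gamma_1)^m$, and let $p_\Phi$ be the projection onto
the vectors supported over $\Phi$. The left side of (\ref{trace}) is the von
Neumann $\Gamma_0$-dimension of the closure of
$Z\cap B_\Phi^m\cap\cN(\Gamma_1)^m$. This space is fixed by $p$ and by
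$p_\Phi$. So its dimension is at most the $\Gamma_0$-trace of
$p_\Phi pp_\Phi$, which is the right side.

Let $P_*$ be a free resolution of $M$ over $F*K$. By taking a direct limit,
the hypothesis gives $\Tor_i^{F*K_0}(\cU_0,M)=0$. Thus $B\otimes_{F*K}P_*$ is
exact in degree $i$. Take $m$ basis elements of $P_i$. On them the boundary
map is given by a finite matrix $a$, whose entries are supported over a
finite non-empty set $\Sigma\subset K/K_0$. Let $Z=\{z\in\cU_1^m:za=0\}$, and
let $Z'$ be the $\cU_1$-span of $Z\cap B^m$. Then $Z'$ consists of
boundaries. We apply (\ref{trace}) to the kernel and to the image of $a$ on
$B_\Phi^m$, and obtain
$$
m|\Phi|\le|\Phi|\dim Z'+|\Phi\Sigma|\,(m-\dim Z).
$$
Along a F{\o}lner sequence this gives $\dim Z/Z'=0$. The module
$\Tor_i^{F*K}(\cU_1,M)$ is a directed union of quotients of such modules
$Z/Z'$, so it has dimension zero. \ Q.E.D.

\begin{lem}
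\label{spread}
Every finitely generated non-abelian free subgroup $S\le G$ lies in a
subgroup $L\le G$ with the following properties.
\begin{enumerate}
\item[(i)] The natural map $V_S(F)\to V_L(F)$ is surjective.
\item[(ii)] $\beta(L)\ge b(G)$.
\item[(iii)] $N(H,L)\le\beta(H)$ for every free-by-amenable $H\le G$.
\end{enumerate}
\end{lem}
{\it Proof: } For $S\le D\le G$, let $J_D$ be the kernel of
$F[G/S]\to F[G/D]$. Let $\cL$ be the set of finitely generated $D\ge S$ with
$\cU\otimes_{F*G}J_D=0$. It contains $S$, and it is directed because
$J_{\langle D,D'\rangle}=J_D+J_{D'}$. We define $L$ to be the union of the
members of $\cL$.

For $D\in\cL$, the long exact sequence shows that $V_S(F)\to V_D(F)$ is
surjective. Its kernel has dimension $\beta(S)-\beta(D)\le\beta(S)-b(G)$.
Passing to the direct limit, we obtain (i) and (ii).

Let $T\le G$ be any finitely generated free subgroup. We claim that the
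$T$-module $I(G/L)$ has zero fragment. By Lemma~\ref{perm}, it is enough to
show that $xL=yL$ whenever $\delta_{xL}-\delta_{yL}$ lies in the fragment.
Tensor products commute with direct limits. So there are a $D\in\cL$ and a
finite union $Y$ of $T$-orbits in $G/D$ such that $\delta_{xD}-\delta_{yD}$
lies in $U=\fr I(Y)$. The $T$-module $I(Y)$ is finitely generated. Hence, by
Lemmas~\ref{fragment} and \ref{perm}, $U$ is generated by finitely many
differences $\delta_{x_iD}-\delta_{y_iD}$. Let $D'$ be generated by $D$ and
the elements $x_i^{-1}y_i$. Then $J_{D'}/J_D$ is the $G$-submodule of
$F[G/D]$ generated by $U$. As $U$ is a torsion $T$-module, we have
$\cU\otimes_{F*G}(J_{D'}/J_D)=0$, and so $D'\in\cL$. Since $xD'=yD'$, the
claim follows.

Thus $V_T(I(G/L))=0$ for all such $T$, and Lemma~\ref{amenable} gives
$\dim V_H(I(G/L))=0$. By (\ref{shapiro}),
$$
N(H,L)=\dim V_H(F[G/L])\le\dim V_H(F)=\beta(H),
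$$
which is (iii). \ Q.E.D.

\begin{prop}
\label{generic}
Let $H\le G$ be finitely generated and free-by-amenable, and let $j,n\ge1$ be
integers with $j\,b(G)>n\beta(H)$. Let $X$ be the disjoint union of $n$
copies of $G/H$. Then for every free-by-amenable $K\le G$, the kernel of the
map $V_K(FX)\to V_K(F)^j$ induced by the generic map has dimension zero.
\end{prop}
{\it Proof: } Suppose that $R=\ker\Psi$ has an atom $S$, and let $L$ be given
by Lemma~\ref{spread}. By Proposition~\ref{atom} and (i), the composition
$$
V_S(FX)\to V_S(F)^j\to V_L(F)^j
$$
is surjective. It factors through $V_L(FX)$. So (ii), (\ref{shapiro}) and
(iii) yield
$$
j\,b(G)\le j\beta(L)\le\dim V_L(FX)=nN(H,L)\le n\beta(H),
$$
contrary to our assumption.

Hence $V_S(R)=0$ for every finitely generated free $S\le G$. By
Lemma~\ref{amenable}, both $V_K(R)$ and $\Tor_2^{F*K}(\cU,F^j/\Psi(FX))$ have
dimension zero. Therefore so have the kernels of the two maps
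$V_K(FX)\to V_K(\Psi(FX))\to V_K(F)^j$. \ Q.E.D.\\

\noindent{\it Proof of Theorem~\ref{thm:main}: } If $j/n>\beta(H)/b(G)$, then
Proposition~\ref{generic} and (\ref{shapiro}) give $nN(H,K)\le j\beta(K)$.
Let $j/n$ tend to $\beta(H)/b(G)$. \ Q.E.D.\\

\noindent{\it Proof of Theorem~\ref{thm:hall}: } Let $H$ be finitely
generated, and let $G_1\ge G_2\ge\cdots$ be subgroups of finite index with
intersection $H$. We use Proposition~\ref{generic} with $K=G$, $n=1$ and
$j>\beta(H)/b(G)$. The variables $t_1,\ldots,t_j$ attached to the coset
$H\in X$ commute with $H$. Let $\fa_L$ denote the augmentation ideal of
$\C L$, so that $H_1(L;\cU)$ is the kernel of $\cU\otimes_{\C L}\fa_L\to\cU$.
Consider
$$
\theta:\cU\otimes_{\C H}\fa_H\to(\cU\otimes_{\C G}\fa_G)^j,\qquad
\theta(u\otimes a)=(ut_1\otimes a,\ldots,ut_j\otimes a).
$$
As $t_1$ is invertible, the kernel of $\theta$ lies in
$H_1(H;\cU)=V_G(FX)$. There $\theta$ is the map induced by $\Psi$. So
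$\dim\ker\theta=0$.

Let $\Gamma_i$ be defined like $\Gamma$, with $G/G_i$ in place of $G/H$, and
let $\theta_i$ be the corresponding map over $\cU(\Gamma_i)$. The $\Gamma_i$
are quotients of $\Gamma$ by a descending chain of normal subgroups with
trivial intersection. For any finite matrix $a$ over $\C\Gamma$, the weak
convergence of spectral measures therefore gives Kazhdan's inequality for von
Neumann ranks (see \cite[Chapter 13]{Luc02}),
$$
\liminf_{i\to\infty}\rk_{\Gamma_i}a\ge\rk_\Gamma a.
$$
Let $J$ be the Fox matrix of a finite presentation of $G$, so that $J$
presents $\fa_G$. Let $a$ be the block diagonal sum of $j$ copies of $J$,
with one further row $(t_1d_h,\ldots,t_jd_h)$ for each generator $h$ of $H$,
where $d_h$ is the row of Fox derivatives of $h$. The image of $\theta_i$ has
dimension $\rk_{\Gamma_i}a-j\rk_GJ$, and likewise for $\theta$. The domains
of all these maps have the same finite dimension. It follows that
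$\dim\ker\theta_i\to0$.

In $\Gamma_i$ the elements $t_l$ commute with $G_i$, so $\theta_i$ factors
through $\cU(\Gamma_i)\otimes_{\C G_i}\fa_{G_i}$. Hence the dimension of the
kernel of $H_1(H;\cU(G))\to H_1(G_i;\cU(G))$ tends to zero. By Linnell
\cite{Lin93}, for a torsion-free free-by-(elementary amenable) group $G$
there is a division ring between $\C G$ and $\cU(G)$. So this dimension is an
integer, and it is zero for large $i$. \ Q.E.D.\\

\noindent{\it Proof of Corollary~\ref{cor:klein}: } Elementary Kleinian
groups are virtually abelian. Let $L\le G$ be finitely generated and
non-elementary. It is virtually a $3$-manifold group of cohomological
dimension at most two, and hence virtually free-by-cyclic (Kielak and Linton
\cite{KL24}). So $L$ is free-by-amenable, and $\beta(L)=-\chi(L)$ by the
remark after Lemma~\ref{amenable}. The orbifold $\mathbb H^3/L$ has a compact
core $O$ (Feighn and Mess \cite{FeM91}), and $\chi(L)=\frac12\chi(\partial O)$.
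The components of $\partial O$ are closed orientable $2$-orbifolds of
non-positive Euler characteristic. One of them is hyperbolic, since the
volume is infinite. Its Euler characteristic is at most $-1/42$, and at most
$-2$ if $L$ is torsion-free. Thus $b(G)\ge1/84$, and $b(G)\ge1$ in the
torsion-free case. \ Q.E.D.

\section{Abelian hierarchies}
\label{sec:hier}

It remains to check that Theorems~\ref{thm:main} and \ref{thm:hall} apply to
the groups in Conjecture~\ref{conj:FM}. We call these groups
\emph{admissible}; they are finitely presented. An admissible group is
\emph{tidy} if its virtually abelian subgroups are abelian and it has a
hierarchy without finite index steps. Finite index subgroups of tidy groups
are tidy. The arguments below are of a familiar kind, compare Wise
\cite[Chapter 18]{Wis21}. We give them because admissible groups need not be
tidy.

We use the basic theory of relatively hyperbolic groups, see Osin
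\cite{Osi06} and Hruska \cite{Hru10}. In an admissible group, a subgroup that
contains no non-abelian free group is virtually abelian. Every non-trivial
virtually abelian subgroup lies in a unique maximal one, and we call these
maximal subgroups \emph{elementary}. They are self-normalizing, and the
non-cyclic ones form finitely many conjugacy classes. A \emph{peripheral
family} is a finite family of pairwise non-conjugate elementary subgroups
that represents all non-cyclic classes. The group is hyperbolic relative to
any such family.

Let $\cV$ be the class of hyperbolic virtually compact special groups. If $G$
is hyperbolic relative to $P_1,\ldots,P_k$ and $N_i\lhd P_i$, then the
\emph{filling} along the $N_i$ is the quotient of $G$ by their normal
closure. We quote four theorems.
\begin{enumerate}
\item[(A)] If the $N_i$ avoid a certain finite set of non-trivial elements,
then the $P_i/N_i$ embed into the filling, which is hyperbolic relative to
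them (Osin \cite{Osi07}).
\item[(B)] A hyperbolic group that splits as a finite graph of groups in
$\cV$ with quasiconvex edge groups is in $\cV$ (Wise \cite{Wis21}, see also
\cite{AGM16}).
\item[(C)] If $G\in\cV$, then there are finite index subgroups $P_i'\le P_i$
such that every filling along finite index normal subgroups $N_i\le P_i'$ is
in $\cV$ (Wise \cite{Wis21}, see also \cite{AGM16}).
\item[(D)] A group in $\cV$ virtually embeds into a right-angled Artin group,
and its quasiconvex subgroups are separable (Haglund and Wise \cite{HW08}).
\end{enumerate}

The first lemma describes the tree of cylinders of Guirardel and Levitt
\cite{GL11}.

\begin{lem}
\label{cylinders}
Let an admissible group $G$ be an amalgam or HNN extension over an abelian
group. Then the factors are hyperbolic relative to virtually abelian
subgroups. Moreover $G$ splits as a finite graph of groups as follows. Each
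vertex group is a conjugate $B$ of a factor, or an elementary subgroup $E$.
Each non-trivial edge group is of the form $B\cap E$, and joins $B$ to $E$.
The non-trivial edge groups at $B$ are pairwise non-conjugate elementary
subgroups of $B$. Every non-cyclic elementary subgroup of $G$ is conjugate
into a vertex group.
\end{lem}
{\it Proof: } The edge group is relatively quasiconvex, hence so are the
factors \cite{BW13}, and they are hyperbolic relative to the induced
peripheral structure \cite{Hru10}. If the edge group is trivial, we keep the
given splitting. Otherwise we label each edge of the Bass--Serre tree by the
elementary subgroup containing its stabilizer. Two edges with the same label
are fixed by commuting non-trivial elements, whose fixed trees must meet. So
the edges with label $E$ form a subtree, and its stabilizer is $E$. Replacing
each such subtree by the cone on its vertices, we obtain the required tree. A
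non-cyclic elementary subgroup that is not a label acts on the original tree
with trivial edge stabilizers, so it fixes a vertex. \ Q.E.D.

\begin{lem}
\label{filling}
Let $G$ be tidy with peripheral family $P_1,\ldots,P_k$. There is a finite
set $\Phi\subset G\setminus\{1\}$, meeting each $P_i$, with the following
property. Let $N_i\le P_i$ be such that $P_i/N_i$ has torsion-free rank one,
and all elements of $\Phi\cap P_i$ have infinite order in $P_i/N_i$. Then the
conclusion of (A) holds, and the filling is in $\cV$.
\end{lem}
{\it Proof: } If $\Phi$ is large enough, then (A) applies. The filling is
then hyperbolic, as the $P_i/N_i$ are virtually cyclic. We prove that it is
in $\cV$ by induction on the length of the hierarchy, the abelian case being
clear. For an elementary subgroup $P$, let $N_P=gN_ig^{-1}$ if
$P=gP_ig^{-1}$, and let $N_P=1$ if $P$ is conjugate to no $P_i$. Note that
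$N_P=1$ whenever $P$ is cyclic.

Apply Lemma~\ref{cylinders} to the last step of the hierarchy. For each
vertex group $B$ choose a peripheral family that contains the non-trivial
edge groups at $B$. Its members have the form $P\cap B$ with $P$ elementary
in $G$. If $\Phi$ is large enough, then the induction hypothesis applies to
the filling $\bar B$ of $B$ along the groups $N_P\cap B$. The kernels of
$B\to\bar B$ and $E\to E/N_E$ agree on $B\cap E$. So the filling of $G$ is a
graph of groups with vertex groups $\bar B$ and $E/N_E$, and with virtually
cyclic edge groups. It is in $\cV$ by (B). \ Q.E.D.

We write $m\Lambda$ for the group of $m$-th powers in an abelian group
$\Lambda$. A \emph{lattice} in a virtually abelian group is a free abelian
normal subgroup of finite index.

\begin{lem}
\label{tidy}
Every admissible group has a tidy subgroup of finite index.
\end{lem}
{\it Proof: } We begin with a claim. Let $B$ be admissible with a tidy normal
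subgroup $B_0$ of finite index, and let $\Lambda_i$ be lattices in the
members $P_i$ of a peripheral family of $B$. Then for all sufficiently
divisible $m$ there is a finite index normal subgroup $B'$ of $B$ with
$B'\le B_0$ and $B'\cap P_i=m\Lambda_i$ for all $i$.

Suppose first that $B=B_0$, and let $\Phi$ be given by Lemma~\ref{filling}.
Choose finitely many tuples of homomorphisms $\lambda_i:P_i\to\Q$, integral
on $\Lambda_i$ and vanishing nowhere on $\Phi\cap P_i$, such that for each
$i$ the chosen $\lambda_i$ generate ${\rm Hom}(\Lambda_i,\Z)$. For each
tuple, the filling along the $\ker\lambda_i$ is in $\cV$. We apply (A) and
(C) to this filling. If $m$ is sufficiently divisible, then the filling of
$B$ along the $\lambda_i^{-1}(m\Z)$ is in $\cV$, and the finite groups
$P_i/\lambda_i^{-1}(m\Z)$ embed into it. It is residually finite by (D). So
some finite index normal subgroup of $B$ meets each $P_i$ in
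$\lambda_i^{-1}(m\Z)$. The intersection of these subgroups over all tuples
meets $P_i$ in $m\Lambda_i$.

In general we pass to a common multiple and assume that $\Lambda_i\le B_0$.
We apply the previous case to $B_0$ and to the $B$-conjugates of the pairs
$(P_i\cap B_0,\Lambda_i)$, which form finitely many $B_0$-classes. Then we
intersect the $B$-conjugates of the resulting subgroup. This proves the
claim.

The lemma is proved by induction on the length of the hierarchy. A finite
index step causes no difficulty, so we may use the splitting of $G$ given by
Lemma~\ref{cylinders}. For each vertex group $E$ choose a lattice $\Lambda_E$
that meets each adjacent edge group in a direct summand of $\Lambda_E$; a
suitable multiple of any lattice will do. Then
$m\Lambda_E\cap B=m(\Lambda_E\cap B)$ for adjacent $B$. By the induction
hypothesis and the claim, for a suitable $m$ there are tidy finite index
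normal subgroups $B'\lhd B$ that agree with the $m\Lambda_E$ on the edge
groups. So $G$ maps onto a graph of the finite groups $B/B'$ and
$E/m\Lambda_E$, which is virtually free. Let $G'$ be the preimage of a free
normal subgroup of finite index. It is a finite graph of conjugates of the
groups $B'$ and $m\Lambda_E$, with free abelian edge groups. Its non-cyclic
elementary subgroups are conjugate into vertex groups. Hence $G'$ is tidy.
\ Q.E.D.\\

\noindent{\it Proof of Theorem~\ref{thm:FM}: } Let $G$ be admissible, and let
$G_0$ be a tidy normal subgroup of finite index. Fix a hierarchy of $G_0$
without finite index steps. Choose a peripheral family $P_1,\ldots,P_k$ of
$G_0$ such that every non-trivial edge group of the hierarchy is conjugate
into some $P_i$.

We first show that $G$ is free-by-(virtually nilpotent), as Kochloukova
\cite{Koc10} did for limit groups. Taking tuples $(\lambda_i)$ as in the last
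proof, we obtain finitely many fillings of $G_0$ in $\cV$. In each of them
the $P_i$ have infinite cyclic images, and each $P_i$ embeds into their
product. Right-angled Artin groups are residually torsion-free nilpotent. So
by (D), each of these fillings has a virtually nilpotent quotient in which
the images of the $P_i$ remain infinite. Hence $G_0$ has a normal subgroup
with virtually nilpotent quotient that meets all edge groups of the hierarchy
trivially. By induction along the hierarchy, this subgroup is a free product
of free groups, and so it is free. The intersection of its $G$-conjugates is
the required normal subgroup of $G$.

By Bigdely and Wise \cite{BW13}, if a group is hyperbolic relative to
Noetherian subgroups and is built from small groups by amalgams and HNN
extensions over finitely generated small groups, then its finitely generated
subgroups are relatively quasiconvex. Here small means having no non-abelian
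free subgroup. This applies to $G_0$, and the conclusion passes to $G$.
Consequently, finitely generated subgroups of $G$ have finitely generated
intersections \cite{Hru10} and finite classifying spaces \cite{Dah03}. By the
remark after Lemma~\ref{amenable},
\begin{equation}
\label{euler}
\bar\chi(L)=\beta(L)\mbox{ \ for every finitely generated $L\le G$.}
\end{equation}

Next we show that $\beta(L)>0$ for every non-abelian $L\le G_0$, by induction
along the hierarchy. The group $L$ acts on a tree with abelian edge
stabilizers. If some vertex stabilizer $L_v$ is non-abelian, then the
Mayer--Vietoris sequence gives $\beta(L)\ge\beta(L_v)>0$. Otherwise $L$
contains a hyperbolic element, and has a minimal subtree. If all edges of
this subtree had non-trivial stabilizers in $L$, then all its vertex
stabilizers would lie in one elementary subgroup. This subgroup would be
normalized by $L$, and so $L$ would be abelian. Hence $L$ is a non-trivial
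free product of infinite groups, and $\beta(L)\ge1$. Since $\beta$ is
multiplicative in finite index, and is an integer on finitely generated
subgroups by (\ref{euler}), we obtain $b(G)\ge1$. Now Theorem~\ref{thm:main}
and (\ref{euler}) give the inequality in Conjecture~\ref{conj:FM}.

By Theorem~\ref{thm:hall}, it remains to show that finitely generated
subgroups of $G$ are separable, and it is enough to do this in $G_0$. Let
$H\le G_0$ be finitely generated, and let $g\in G_0\setminus H$. By Manning
and Mart\'{\i}nez-Pedroza \cite{MMP10}, $H$ lies in a relatively quasiconvex
subgroup $H'$ with $g\notin H'$ that meets each conjugate of each $P_i$
trivially or in a subgroup of finite index. By Agol, Groves and Manning
\cite{AGM09}, there is an $m$ such that in every filling along finite index
subgroups of the $mP_i$, the image of $H'$ is quasiconvex and does not
contain the image of $g$. One of these fillings is in $\cV$: first apply
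Lemma~\ref{filling} with $N_i=m\ker\lambda_i$ for a tuple $(\lambda_i)$ as
above, and then apply (C). By (D), some finite quotient of $G_0$ separates
$g$ from $H$. \ Q.E.D.

\begin{thebibliography}{99}

\bibitem{AGM09} I. Agol, D. Groves, J.F. Manning: Residual finiteness, QCERF
and fillings of hyperbolic groups. Geom. Topol. 13 (2009).

\bibitem{AGM16} I. Agol, D. Groves, J.F. Manning: An alternate proof of
Wise's malnormal special quotient theorem. Forum Math. Pi 4 (2016).

\bibitem{AJ22} Y. Antol\'{\i}n, A. Jaikin-Zapirain: The Hanna Neumann
conjecture for surface groups. Compos. Math. 158 (2022).

\bibitem{BSZ} C. Bachoc, O. Serra, G. Z\'emor: Revisiting Kneser's theorem
for field extensions. Combinatorica 38 (2018).

\bibitem{BD78} G.M. Bergman, W. Dicks: Universal derivations and universal
ring constructions. Pacific J. Math. 79 (1978).

\bibitem{BW13} H. Bigdely, D.T. Wise: Quasiconvexity and relatively
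hyperbolic groups that split. Michigan Math. J. 62 (2013).

\bibitem{BPS} K.J. B\"or\"oczky, P.P. P\'alfy, O. Serra: On the cardinality
of sumsets in torsion-free groups. Bull. Lond. Math. Soc. 44 (2012).

\bibitem{BK} K. Brown, O. Kharlampovich: Quantifying separability in limit
groups via representations. arXiv:2303.03644.

\bibitem{CG86} J. Cheeger, M. Gromov: $L_2$-cohomology and group cohomology.
Topology 25 (1986).

\bibitem{Coh06} P.M. Cohn: Free ideal rings and localization in general
rings. Cambridge University Press, 2006.

\bibitem{Dah03} F. Dahmani: Classifying spaces and boundaries for relatively
hyperbolic groups. Proc. London Math. Soc. 86 (2003).

\bibitem{DI08} W. Dicks, S.V. Ivanov: On the intersection of free subgroups
in free products of groups. Math. Proc. Cambridge Philos. Soc. 144 (2008).

\bibitem{Ele03} G. Elek: On the analytic zero divisor conjecture of Linnell.
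Bull. London Math. Soc. 35 (2003).

\bibitem{FeM91} M. Feighn, G. Mess: Conjugacy classes of finite subgroups of
Kleinian groups. Amer. J. Math. 113 (1991).

\bibitem{FM} S.P. Fisher, I. Morales: The Hanna Neumann conjecture for graphs
of free groups with cyclic edge groups. arXiv:2311.12910.

\bibitem{Fri15} J. Friedman: Sheaves on graphs, their homological invariants,
and a proof of the Hanna Neumann conjecture. Mem. Amer. Math. Soc. 233
(2015).

\bibitem{GL11} V. Guirardel, G. Levitt: Trees of cylinders and canonical
splittings. Geom. Topol. 15 (2011).

\bibitem{HW08} F. Haglund, D.T. Wise: Special cube complexes. Geom. Funct.
Anal. 17 (2008).

\bibitem{Ham96} Y.O. Hamidoune: An isoperimetric method in additive theory.
J. Algebra 179 (1996).

\bibitem{Hru10} G.C. Hruska: Relative hyperbolicity and relative
quasiconvexity for countable groups. Algebr. Geom. Topol. 10 (2010).

\bibitem{Hug70} I. Hughes: Division rings of fractions for group rings. Comm.
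Pure Appl. Math. 23 (1970).

\bibitem{Jai} A. Jaikin-Zapirain: Free groups are $L^2$-subgroup rigid.
arXiv:2403.09515.

\bibitem{JLi25} A. Jaikin-Zapirain, M. Linton: On the coherence of
one-relator groups and their group algebras. Ann. of Math. 201 (2025).

\bibitem{JL20} A. Jaikin-Zapirain, D. L\'opez-\'Alvarez: The strong Atiyah
and L\"uck approximation conjectures for one-relator groups. Math. Ann. 376
(2020).

\bibitem{KL24} D. Kielak, M. Linton: Group rings of three-manifold groups.
Proc. Amer. Math. Soc. 152 (2024).

\bibitem{KZ} A.A. Klyachko, A.O. Zakharov: An analogue of the strengthened
Hanna Neumann conjecture for virtually free groups and virtually free
products. arXiv:2106.05821.

\bibitem{Koc10} D.H. Kochloukova: On subdirect products of type $FP_m$ of
limit groups. J. Group Theory 13 (2010).

\bibitem{LM} N. Lazarovich, Z. Munro: On intersections of locally quasiconvex
subgroups. arXiv:2608.15747.

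\bibitem{LL78} J. Lewin, T. Lewin: An embedding of the group algebra of a
torsion-free one-relator group in a field. J. Algebra 52 (1978).

\bibitem{Lin93} P.A. Linnell: Division rings and group von Neumann algebras.
Forum Math. 5 (1993).

\bibitem{Luc02} W. L\"uck: $L^2$-invariants: theory and applications to
geometry and $K$-theory. Springer, 2002.

\bibitem{MMP10} J.F. Manning, E. Mart\'{\i}nez-Pedroza: Separation of
relatively quasiconvex subgroups. Pacific J. Math. 244 (2010).

\bibitem{Min12} I. Mineyev: Submultiplicativity and the Hanna Neumann
conjecture. Ann. of Math. 175 (2012).

\bibitem{Osi06} D.V. Osin: Elementary subgroups of relatively hyperbolic
groups and bounded generation. Internat. J. Algebra Comput. 16 (2006).

\bibitem{Osi07} D.V. Osin: Peripheral fillings of relatively hyperbolic
groups. Invent. Math. 167 (2007).

\bibitem{PT11} J. Peterson, A. Thom: Group cocycles and the ring of
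affiliated operators. Invent. Math. 185 (2011).

\bibitem{Wis21} D.T. Wise: The structure of groups with a quasiconvex
hierarchy. Ann. of Math. Studies 209, Princeton University Press, 2021.

\end{thebibliography}

\end{document}
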